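# Martin's Axiom for ℵ₁ dense sets implies that every homomorphism from C(X) is continuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{MA}_{\aleph_1}$ implies that every algebra homomorphism from $C(X)$ into a Banach algebra is continuous. This answers negatively Woodin's question whether $\mathrm{MA}+\neg\mathrm{CH}$ is consistent with a discontinuous homomorphism. Martin's Axiom for $\sigma$-linked posets suffices, and there is no upper bound on the continuum. The conclusion extends to all C\*-algebras.

## 1. Introduction

For a compact Hausdorff space $X$, let $C(X)$ be the Banach algebra of continuous complex functions on $X$. Homomorphisms are complex-linear and multiplicative. Kaplansky [12] showed that every algebra norm on $C(X)$ dominates the supremum norm. His question whether all such norms are equivalent amounts to asking whether the following holds.

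> **NDH.** For every compact Hausdorff $X$, every homomorphism from $C(X)$ into a Banach algebra is continuous.

### Previous results

- Dales [6] and Esterle [10] proved that CH refutes NDH.
- Solovay and Woodin proved that NDH is consistent. Woodin constructed a model of $\mathrm{MA}+\mathfrak c=\aleph_2+\mathrm{NDH}$; see [7]. The Proper Forcing Axiom implies NDH, and Todorčević [16, §8] derived NDH from the Open Coloring Axiom (OCA).
- Woodin [17] showed that NDH fails after adding $\aleph_2$ Cohen reals to a model of CH. Dumas [9] obtained its failure with $\mathfrak c=\aleph_3$.
- Woodin asked whether the failure of NDH is consistent with $\mathrm{MA}+\neg\mathrm{CH}$; see [1]. Aoki [1] gave a partial positive answer: the failure is consistent with $\neg\mathrm{CH}$ and the forcing axiom for a restricted class of ccc posets, called $\mathrm{EPC}_{\aleph_1}+\mathrm{ProjCes}(E)$.

To my knowledge, Woodin's question has remained open.

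### New results

Let $r\ge2$ be an integer. A poset is *$\sigma$-$r$-linked* if it is a countable union of sets in each of which any $r$ elements have a common extension in the poset. For $r=2$ we say *$\sigma$-linked*. The axiom $\mathrm{MA}_{\aleph_1}(\sigma\text{-}r\text{-linked})$ says that any $\aleph_1$ dense subsets of such a poset are met by a filter. It follows from $\mathrm{MA}+\neg\mathrm{CH}$.

**Theorem A.** *If $\mathrm{MA}_{\aleph_1}(\sigma\text{-}r\text{-linked})$ holds for some $r\geq2$, then NDH holds. In particular, $\mathrm{MA}+\neg\mathrm{CH}$ implies NDH.*

**Corollary B.** *Under the same hypothesis, every algebra norm on $C(X)$ is equivalent to the supremum norm, and every homomorphism from a C\*-algebra into a Banach algebra is continuous.*

### Method

Our argument resembles a scheme of Dow [8, Proposition 2.4 and Theorem 4.4]. He obtains a consequence of OCA, about products of Fréchet spaces, in $\sigma$-linked extensions with arbitrarily large continuum. His idea is that a counterexample gives rise to a Luzin gap which a $\sigma$-linked poset would have to split. A pigeonhole argument shows that no such splitting exists.

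Here a discontinuous homomorphism gives a seminorm on $c_0$ modulo an ultrafilter $\mathcal U$. We build a nested $\omega_1$-sequence of intervals that has a Luzin property with respect to a sequence of associated seminorms. A $\sigma$-linked poset then splits this nest modulo $\mathcal U$, which is a contradiction.

The main new step is the construction of the nest (Theorem 5.1). Dow obtains his Luzin gap by proper forcing. We construct ours outright, coding information into real scalars. This is why the result holds in every model of the axiom.

Apart from textbook facts, the proof of Theorem A uses only the Bade–Curtis theorem, stated in Section 3. Throughout, "almost all" means "all but finitely many".

## 2. Two consequences of the forcing axiom

In this section assume $\mathrm{MA}_{\aleph_1}(\sigma\text{-}r\text{-linked})$.

Results like the first lemma are known under full MA; see [7, Chapter 6] and Fremlin–Nyikos [11]. The use of $r$ parallel stems is in the spirit of the separation of multiple gaps by Avilés and Todorčević [2].

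**Lemma 2.1 (splitting).** *Let $I_\alpha(m)$, for $\alpha<\omega_1$ and $m\in\omega$, be open intervals of $\mathbb R$. Suppose that for each finite $F\subseteq\omega_1$ the set*
$$I_F(m)=\bigcap_{\alpha\in F}I_\alpha(m)$$
*is nonempty for almost all $m$. Then for each free ultrafilter $\mathcal U$ on $\omega$ there is $x\in\mathbb R^\omega$ such that*
$$\{m:x(m)\in I_\alpha(m)\}\in\mathcal U\qquad\text{for all }\alpha<\omega_1.$$

*Proof.* Put $I_\emptyset(m)=\mathbb R$. A condition is a tuple $(n,F,s_1,\dots,s_r)$ such that $n\in\omega$, $F\subseteq\omega_1$ is finite, each $s_i\in\mathbb Q^n$, and $I_F(m)\ne\emptyset$ for all $m\ge n$. A condition $(n',F',s'_1,\dots,s'_r)$ extends it if $n'\ge n$, $F'\supseteq F$, each $s_i'$ extends $s_i$, and

> for each $m\in[n,n')$ there is $i$ with $s_i'(m)\in I_F(m)$.

This relation is transitive.

Consider $r$ conditions with the same $(n,s_1,\dots,s_r)$ and with finite sets $F_1,\dots,F_r$. Let $F=\bigcup_iF_i$. Choose $n'\ge n$ such that $I_F(m)\neq\emptyset$ for all $m\ge n'$. Extend each $s_i$ to length $n'$ by choosing its new values in $\mathbb Q\cap I_{F_i}(m)$. Together with $n'$ and $F$, this gives a common extension. So the poset is $\sigma$-$r$-linked.

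Any condition can be lengthened arbitrarily, using values in $\mathbb Q\cap I_F(m)$. Once it is long enough, any prescribed finite set can be added to $F$. A filter meeting the corresponding $\aleph_1$ dense sets therefore gives $x_1,\dots,x_r\in\mathbb Q^\omega$ with the following property:

> for each finite $F\subseteq\omega_1$ and almost all $m$, some $x_i(m)$ lies in $I_F(m)$.

One of the $x_i$ is as required. Otherwise choose $\alpha_i$ with $\{m:x_i(m)\notin I_{\alpha_i}(m)\}\in\mathcal U$ for each $i$. The intersection of these $r$ sets is infinite, contradicting the property above for $F=\{\alpha_1,\dots,\alpha_r\}$. ∎

The second lemma is the standard localization property; compare Bartoszyński [4].

**Lemma 2.2.** *Let $D$ be countable and let $d_\alpha\in D^\omega$ for $\alpha<\omega_1$. There are sets $S(k)\subseteq D$ with $|S(k)|\le2^k$ such that, for each $\alpha$, we have $d_\alpha(k)\in S(k)$ for almost all $k$.*

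*Proof.* A condition consists of a stem $(S(k))_{k<n}$, where $S(k)\subseteq D$ and $|S(k)|\le 2^k$, and a finite $F\subseteq\omega_1$ with $r|F|\le2^n$. An extension lengthens the stem and enlarges $F$. It must satisfy $d_\alpha(k)\in S(k)$ for every new $k$ and every $\alpha$ in the old $F$.

Given $r$ conditions with the same stem of length $n$, the union $F$ of their finite sets has size at most $2^n$. Extend the stem by $S(k)=\{d_\alpha(k):\alpha\in F\}$ until its length $n'$ satisfies $r|F|\le2^{n'}$. This gives a common extension, so the poset is $\sigma$-$r$-linked. In the same way, the conditions with $\alpha\in F$ and stem of length at least $n$ are dense, for each $\alpha$ and $n$. A filter meeting these sets gives $S$. ∎

## 3. Reduction to $c_0$

Let $c_0$ be the algebra of complex null sequences. An *algebra seminorm* is a seminorm satisfying $\|uv\|\le\|u\|\|v\|$. Call an algebra seminorm on $c_0$ *singular* if it is nonzero and vanishes on all finitely supported sequences.

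We use the following part of the structure theorem of Bade and Curtis [3, §4].

**Theorem (Bade–Curtis).** *Suppose there is a discontinuous homomorphism from $C(X)$ into a Banach algebra. Then there are a finite set $F\subseteq X$ and a nonzero homomorphism $\nu$ from $M_F=\{g\in C(X):g|_F=0\}$ into a Banach algebra such that $\nu(g)=0$ whenever $g$ vanishes on a neighbourhood of $F$.*

The next lemma is a known theorem of ZFC; see Johnson [13] and [7]. We include a proof.

**Lemma 3.1.** *If NDH fails, there are a singular seminorm $\|\cdot\|$ on $c_0$ and a free ultrafilter $\mathcal U$ such that $\|z\|=0$ whenever $z\in c_0$ vanishes on a member of $\mathcal U$.*

*Proof.* Take $F$ and $\nu$ as above. The functions $g\in M_F$ with $0\le g\le1$ span $M_F$, so one of them has $\nu(g)\ne0$. On $A=\{\varphi\in C[0,1]:\varphi(0)=0\}$ define an algebra seminorm by $q(\varphi)=\|\nu(\varphi\circ g)\|$. It vanishes on functions that are zero near $0$, and it is nonzero on the function $t\mapsto t$.

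Let $J_n=[2^{-n-2},2^{-n}]$. Using a partition of unity on $(0,1]$, write $t=w_0(t)+w_1(t)+w_2(t)$, where $w_i\in A$, $0\le w_i(t)\le t$, and $w_i$ vanishes off $\bigcup_mJ_{3m+i}$. Fix $i$ with $q(w_i)>0$. The intervals $K_m=J_{3m+i}$ are pairwise disjoint. Let $W$ be the ideal of functions in $A$ vanishing off $\bigcup_m K_m$.

For $z\in c_0$, choose $\tilde z\in A$ with constant value $z(m)$ on each $K_m$. Multiplication by $\tilde z$ on $W$ depends only on $z$. It induces an operator of norm at most $q(\tilde z)$ on the normed space $W/(W\cap\ker q)$. Let $\|z\|_0$ be the norm of this operator. Then $\|\cdot\|_0$ is an algebra seminorm vanishing on finitely supported sequences.

It is nonzero. Indeed, let $z(m)=2^{-m}$, and let $w\in W$ equal $2^mw_i$ on $K_m$. Then $q(\tilde zw)=q(w_i)>0$.

Call $Y\subseteq\omega$ *null* if $\|z1_Y\|_0=0$ for all $z\in c_0$. The null sets form a proper ideal containing the finite sets.

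We claim that there is no infinite sequence of pairwise disjoint non-null sets $Y_n$. If there were, factoring and scaling would give $u_n,v_n\in c_0$, supported in $Y_n$, with
$$\|u_nv_n\|_0>n\|v_n\|_0 .$$
After replacing finitely many entries of $u_n$ by zero, we may assume $\sup_m|u_n(m)|\le2^{-n}$. Then $u=\sum_nu_n$ lies in $c_0$ and $uv_n=u_nv_n$. Hence $\|u\|_0>n$ for every $n$, which is impossible.

So some non-null $Y$ cannot be partitioned into two non-null sets. Then $\mathcal U=\{Z\subseteq\omega:Y\setminus Z\text{ is null}\}$ is a free ultrafilter, and $\|z\|=\|z1_Y\|_0$ is as required. ∎

## 4. Scales and nests

In Sections 4 and 5, fix a singular seminorm $\|\cdot\|$ on $c_0$. This section is carried out in ZFC.

Let $E$ be the real vector space of real sequences in $c_0$. For a sequence $u$ and a strictly positive sequence $a$, write $u\ll a$ if $u(m)/a(m)\to0$.

### Scales

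Choose $z\in c_0$ with $\|z\|>0$, and put $h(m)=|z(m)|^{1/2}+2^{-m}$. Since $z/h\in c_0$, we have $\|h\|>0$. Define
$$\mathcal A=\{a\in E: a\text{ is strictly positive and }h\ll a^n\text{ for every }n\ge1\}.$$

**Lemma 4.1.** *The set $\mathcal A$ is nonempty and closed under products, and $\|a\|>0$ for all $a\in\mathcal A$. For every countable $B\subseteq\mathcal A$ there is $a\in\mathcal A$ with $a\ll b$ for all $b\in B$.*

*Proof.* The sequence $1/\log(2+1/h)$ belongs to $\mathcal A$. If $h\ll a^{2n}$ and $h\ll b^{2n}$, then $h\ll(ab)^n$. For $a\in\mathcal A$ we have $0<\|h\|\le\|a\|\,\|h/a\|$.

For the last assertion, let $B=\{b_j:j\in\omega\}$ and put $g_j=\min(1,b_0,\dots,b_j)^2\in\mathcal A$. Choose $0=m_0<m_1<\cdots$ such that $h(m)\le g_j(m)^j$ whenever $j\ge1$ and $m\ge m_j$. Let $a=g_j$ on $[m_j,m_{j+1})$. For each $j$, eventually $a\le b_j^2$, so $a\ll b_j$. For each $n$, eventually $h\le a^{n+1}$, so $a\in\mathcal A$. ∎

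### A sequence of seminorms

Fix $f\in\mathcal A$. We first note that
$$\|f^j\|^{1/j}\to0. \tag{1}$$
For $\lambda\in\mathbb C\setminus\{0\}$, choose $g\in c_0$ with $g(m)=f(m)/(\lambda-f(m))$ for almost all $m$. Then $(\lambda-f)(1+g)=\lambda$ at almost all coordinates. So $\lambda-f$ is invertible in the unitization of the completion of $c_0/\ker\|\cdot\|$. The spectral radius formula gives (1).

Put $\varepsilon_k=2^{-(k+3)^2}$. Successive terms of the sequence $2^{j+2}\varepsilon_j$ have ratio at most $1/2$, so
$$\sum_{j>k}2^{j+2}\varepsilon_j\le2^{k+4}\varepsilon_{k+1}\le\varepsilon_k/4. \tag{2}$$

Using a familiar renorming device (compare Rota [14]), define
$$p_k(z)=\sup_{j\ge0}\varepsilon_k^{-2j}\|f^jz\|\qquad(z\in c_0),$$
where $f^0z=z$. By (1), each $p_k$ is a finite seminorm. It vanishes wherever $\|\cdot\|$ does, and for $u,z\in c_0$,
$$\|z\|\le p_k(z),\qquad p_k(uz)\le\|u\|p_k(z),\qquad p_k(fz)\le\varepsilon_k^2p_k(z).$$
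In particular $p_k(a)>0$ for all $a\in\mathcal A$.

**Lemma 4.2.** *If $a\in\mathcal A$ and $w\ll fa$, there is a positive integer $N$ such that*
$$p_k(w)\le N\varepsilon_k^2p_k(a)\qquad\text{for all }k.$$

*Proof.* Write $w=ufa$ with $u\in c_0$, and take $N\ge\|u\|$. ∎

### Nests

**Definition 4.3.** A *nest* is a sequence $(z_\alpha,a_\alpha)_{\alpha<\gamma}$ in $E\times\mathcal A$ such that, for $\alpha<\beta<\gamma$,
$$a_\beta\ll f^2a_\alpha\qquad\text{and}\qquad z_\beta-z_\alpha\ll f^2a_\alpha .$$
A nest of length $\omega_1$ is *Luzin* if, for every uncountable $T\subseteq\omega_1$ and every positive integer $N$, there are $\alpha<\beta$ in $T$ and $k\in\omega$ with
$$p_k(z_\alpha-z_\beta)>N\varepsilon_k^2\bigl(p_k(a_\alpha)+p_k(a_\beta)\bigr). \tag{3}$$

**Lemma 4.4.** *For every nest of countable length $\gamma$ there is $y\in E$ with $y-z_\alpha\ll f^2a_\alpha$ for all $\alpha<\gamma$. If $a\in\mathcal A$ satisfies $a\ll f^2a_\alpha$ for all $\alpha<\gamma$, then $(y+ca,a)$ extends the nest for every $c\in\mathbb R$.*

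*Proof.* If $\gamma=0$, take $y=0$. If $\gamma=\beta+1$, take $y=z_\beta$.

Otherwise let $(\alpha_j)_{j\in\omega}$ be increasing and cofinal in $\gamma$. Choose $0=m_0<m_1<\cdots$ such that
$$|z_{\alpha_j}(m)-z_{\alpha_i}(m)|\le2^{-j}f(m)^2a_{\alpha_i}(m)\qquad(i\le j,\ m\ge m_j).$$
Let $y=z_{\alpha_j}$ on $[m_j,m_{j+1})$. Then $y-z_{\alpha_i}\ll f^2a_{\alpha_i}$ for each $i$, and in particular $y\in E$. For $\alpha<\alpha_i$ we get
$$y-z_\alpha=(y-z_{\alpha_i})+(z_{\alpha_i}-z_\alpha)\ll f^2a_\alpha .$$
The last assertion of the lemma is immediate. ∎

## 5. Construction of a Luzin nest

**Theorem 5.1.** *If the conclusion of Lemma 2.2 holds, there is a Luzin nest.*

*Proof.* Say that a countable set $D\subseteq E$ *approximates* $a\in\mathcal A$ if, for almost all $k$, there is $d\in D$ with
$$p_k(a-d)<\tfrac14p_k(a).$$
We distinguish two cases.

### Case 1. For every countable $D\subseteq E$ and every $b\in\mathcal A$, some $a\in\mathcal A$ with $a\ll b$ is not approximated by $D$.

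We build the nest recursively. At stage $\beta<\omega_1$, take $y$ from Lemma 4.4. By Lemma 4.1 and the case hypothesis, there is $a_\beta\in\mathcal A$ such that

- $a_\beta\ll f^2a_\alpha$ for all $\alpha<\beta$, and
- the set $\{z_\alpha-y:\alpha<\beta\}$ does not approximate $a_\beta$.

Put $z_\beta=y+a_\beta$. This extends the nest. Since $z_\beta-z_\alpha=a_\beta-(z_\alpha-y)$, there are infinitely many $k$ for which
$$p_k(z_\beta-z_\alpha)\ge\tfrac14p_k(a_\beta)\qquad\text{for all }\alpha<\beta. \tag{4}$$

To check the Luzin property, let $T$ and $N$ be given. There are only countably many sets
$$T_{k,l}=\{\alpha\in T:2^l\le p_k(a_\alpha)<2^{l+1}\}\qquad(k\in\omega,\ l\in\mathbb Z).$$
So some $\beta\in T$ is not the least element of any of them. Choose $k$ satisfying (4) for this $\beta$, and so large that $12N\varepsilon_k^2<1$. By the choice of $\beta$, there is $\alpha<\beta$ in $T$ with $p_k(a_\alpha)<2p_k(a_\beta)$. Then
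$$N\varepsilon_k^2\bigl(p_k(a_\alpha)+p_k(a_\beta)\bigr)\le3N\varepsilon_k^2p_k(a_\beta)<\tfrac14p_k(a_\beta)\le p_k(z_\beta-z_\alpha).$$
This is (3).

### Case 2. There are a countable $D\subseteq E$ and $b\in\mathcal A$ such that $D$ approximates every $a\in\mathcal A$ with $a\ll b$.

In this case countably many linear functionals detect all the small scales. We choose $z_\alpha$ so that the functional used at level $k$ reads off from $z_\alpha$ which functional is used at level $k+1$. The underlying combinatorial idea is related to the nonexistence of strong Q-sequences under $\mathrm{MA}(\sigma\text{-linked})$; see Steprāns [15].

**Step 1: the scales.** By Lemma 4.1, choose $a_\alpha\in\mathcal A$ for $\alpha<\omega_1$ such that $a_\alpha\ll b$, and $a_\beta\ll f^2a_\alpha$ whenever $\alpha<\beta$. Choose $d_\alpha\in D^\omega$ witnessing that $D$ approximates $a_\alpha$. Apply Lemma 2.2 to obtain sets $S(k)\subseteq D$ with $|S(k)|\le 2^k$.

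After passing to an uncountable subsequence and reindexing, there is a single $k_0$ such that, for all $\alpha$ and all $k\ge k_0$,
$$d_\alpha(k)\in S(k)\qquad\text{and}\qquad p_k\bigl(a_\alpha-d_\alpha(k)\bigr)<\tfrac14p_k(a_\alpha). \tag{5}$$
Consequently
$$\tfrac34p_k(a_\alpha)\le p_k(d_\alpha(k))\le\tfrac54p_k(a_\alpha)\qquad(k\ge k_0). \tag{6}$$
For each $k$, fix an injection $i_k:S(k+1)\to\mathbb Z/2^{k+1}\mathbb Z$.

**Step 2: the functionals.** For each $k$ and each $d\in D$ with $p_k(d)>0$, use the Hahn–Banach theorem to fix a real-linear functional $\mu_{k,d}:E\to\mathbb R$ with
$$\mu_{k,d}(d)=1\qquad\text{and}\qquad|\mu_{k,d}(z)|\le\frac{p_k(z)}{p_k(d)}\quad(z\in E). \tag{7}$$
For $k\ge k_0$ write $\mu^\alpha_k=\mu_{k,d_\alpha(k)}$. By (5), (6) and (7), $|\mu_k^\alpha(a_\alpha)-1|\le1/3$. In particular,
$$\tfrac12\le\mu_k^\alpha(a_\alpha)\le2. \tag{8}$$

**Step 3: the centres.** We recursively choose $z_\alpha$, and integers $n^\alpha_k$ for $k\ge k_0$, so that $(z_\alpha,a_\alpha)_{\alpha<\omega_1}$ is a nest and
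$$n_k^\alpha\bmod 2^{k+1}=i_k\bigl(d_\alpha(k+1)\bigr),\qquad\bigl|\mu_k^\alpha(z_\alpha)-n_k^\alpha\varepsilon_k\bigr|\le\varepsilon_k/4. \tag{9}$$

At stage $\alpha$, take $y$ from Lemma 4.4. By recursion on $k\ge k_0$, choose a real $t_k$ with $|t_k|\le2^{k+1}\varepsilon_k$, and an integer $n_k^\alpha$ in the residue class prescribed by (9), such that
$$\mu_k^\alpha\bigl(y+(t_{k_0}+\dots+t_k)a_\alpha\bigr)=n_k^\alpha\varepsilon_k .$$
This is possible because the permitted right-hand sides form an arithmetic progression with difference $2^{k+1}\varepsilon_k$. Every real is within $2^k\varepsilon_k$ of this progression, and $\mu_k^\alpha(a_\alpha)\ge1/2$.

Let $c=\sum_{k\ge k_0}t_k$ and $z_\alpha=y+ca_\alpha$. By Lemma 4.4, $(z_\alpha,a_\alpha)$ extends the nest. By (8) and (2),
$$\bigl|\mu_k^\alpha(z_\alpha)-n_k^\alpha\varepsilon_k\bigr|\le2\sum_{j>k}|t_j|\le\sum_{j>k}2^{j+2}\varepsilon_j\le\varepsilon_k/4 .$$
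So (9) holds.

**Step 4: the Luzin property.** Let $T$ and $N$ be given. Choose $k_1\ge k_0$ with $N\varepsilon_{k_1}<3/16$. Choose $\alpha<\beta$ in $T$ with $d_\alpha(k_1)=d_\beta(k_1)$.

Since $a_\beta\ll fa_\alpha$, Lemma 4.2 gives $p_k(a_\beta)/p_k(a_\alpha)\to0$ as $k\to\infty$. By (6), it follows that $d_\alpha(k)\ne d_\beta(k)$ for almost all $k$. Hence there is $k\ge k_1$ with
$$d_\alpha(k)=d_\beta(k)=:d\qquad\text{and}\qquad d_\alpha(k+1)\ne d_\beta(k+1).$$
Then $\mu_k^\alpha=\mu_k^\beta=\mu_{k,d}$. Also $n_k^\alpha\ne n_k^\beta$, because $i_k$ is injective. So (9) gives
$$|\mu_{k,d}(z_\alpha-z_\beta)|\ge\varepsilon_k/2.$$
By (6), $p_k(a_\alpha)+p_k(a_\beta)\le\frac83p_k(d)$. Together with (7), this yields
$$p_k(z_\alpha-z_\beta)\ge\frac{\varepsilon_k}{2}\,p_k(d)\ge\frac{3\varepsilon_k}{16}\bigl(p_k(a_\alpha)+p_k(a_\beta)\bigr).$$
Since $N\varepsilon_k<3/16$, we obtain (3). ∎

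## 6. Proofs of the main results

**Proof of Theorem A.** Suppose NDH fails. Take $\|\cdot\|$ and $\mathcal U$ from Lemma 3.1, and define $\mathcal A$, $f$ and $p_k$ as in Section 4. By Lemma 2.2 and Theorem 5.1, there is a Luzin nest $(z_\alpha,a_\alpha)_{\alpha<\omega_1}$. Put
$$I_\alpha(m)=\{t\in\mathbb R:|t-z_\alpha(m)|<f(m)^2a_\alpha(m)\}.$$
If $F\subseteq\omega_1$ is finite with largest element $\beta$, then $z_\beta(m)\in I_F(m)$ for almost all $m$. So Lemma 2.1 gives $x\in\mathbb R^\omega$ such that
$$Z_\alpha=\{m:x(m)\in I_0(m)\cap I_\alpha(m)\}\in\mathcal U\qquad\text{for all }\alpha<\omega_1.$$
Keeping these sets fixed, redefine $x$ to be zero off $Z_0$. This does not change $x$ on any $Z_\alpha$. Now $|x|\le|z_0|+f^2a_0$, so $x\in E$.

Let $w_\alpha=(x-z_\alpha)1_{Z_\alpha}$. Then $|w_\alpha|\le f^2a_\alpha$, so $w_\alpha\ll fa_\alpha$. The sequence $x-z_\alpha-w_\alpha$ vanishes on $Z_\alpha\in\mathcal U$, so every $p_k$ vanishes on it. By Lemma 4.2 there is a positive integer $N_\alpha$ such that
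$$p_k(x-z_\alpha)=p_k(w_\alpha)\le N_\alpha\varepsilon_k^2p_k(a_\alpha)\qquad\text{for all }k.$$

Choose $N$ such that $T=\{\alpha:N_\alpha=N\}$ is uncountable. For all $\alpha,\beta\in T$ and all $k$, the triangle inequality gives
$$p_k(z_\alpha-z_\beta)\le N\varepsilon_k^2\bigl(p_k(a_\alpha)+p_k(a_\beta)\bigr).$$
This contradicts the Luzin property. ∎

**Proof of Corollary B.** Given an algebra norm on $C(X)$, apply Theorem A to the inclusion of $C(X)$ into its completion in that norm. The norm is then bounded by a multiple of the supremum norm. The reverse inequality is Kaplansky's theorem [12].

Now let $\theta$ be a homomorphism from a C\*-algebra into a Banach algebra. After adjoining units, Theorem A shows that $\theta$ is continuous on every commutative C\*-subalgebra. Cuntz [5] proved that a seminorm on a C\*-algebra is continuous if its restriction to every commutative C\*-subalgebra is continuous. Apply this to $a\mapsto\|\theta(a)\|$. ∎

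**Remark.** The hypothesis of Theorem A cannot be replaced by Martin's Axiom for countable posets, which holds in Woodin's Cohen model [17], or by Aoki's fragment [1]. I do not know whether $\mathrm{MA}_{\aleph_1}(\sigma\text{-centered})$ suffices.
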